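\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hh}{\mathcal H}
\newcommand{\fa}{{\bf a}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Generalized solitary waves on deep water]{Generalized solitary waves on deep water and the onset of subharmonic bifurcation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Irrotational gravity waves on deep water cannot be solitary. Computations going back to 1980 show, however, that steep Stokes waves carry steady modulations of very long period. They suggest that in the limit there are steady waves consisting of a Stokes wave with one localized defect. The rigorous theory of subharmonic bifurcation, due to Buffoni, Dancer $\&$ Toland and extended to rotational flows by Kozlov, produces periodic waves only.

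Here we prove that the localized waves exist. They bifurcate from the Stokes wave at which the flow force has its first extremum, and they converge at $\pm\infty$ to two translates of a Stokes wave. Their local wavelength is described by a soliton of an equation of Benjamin--Ono type. We also prove that this extremum is the exact threshold for subharmonic bifurcation. No spectral or nondegeneracy hypothesis is made. The results are Theorems \ref{Tonset} and \ref{Tmain}.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

We consider two-dimensional steady gravity waves on an infinitely deep ideal fluid, without vorticity or surface tension. The classical solutions are the Stokes waves, which are periodic and have one crest per period. They form a branch that starts at the uniform stream and approaches the wave of greatest height; see \cite{BT} and the survey \cite{Sur}. In contrast with finite depth, there are no solitary waves (Hur \cite{Hur}, Ifrim $\&$ Tataru \cite{IT}).

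Chen $\&$ Saffman \cite{CS} found numerically that waves with several unequal crests per period bifurcate from steep Stokes waves. Saffman \cite{Sa} followed these bifurcations to modulations of very long period. Baesens $\&$ MacKay \cite{BM} traced them to one point of the branch, a fold of the flow force, which they computed at steepness about $0.402$. Assuming that the fold is nondegenerate and has a centre manifold, they explained the order of the bifurcations and predicted non-periodic waves, among them connections between periodic ones. Computations of Vanden-Broeck \cite{VB1,VB2} with many crests per period point to \emph{generalized solitary waves}: steady waves which are not periodic, but approach a Stokes wave at both ends.

The rigorous theory rests on Plotnikov's discovery \cite{Pl} that the Morse index grows without bound near the highest wave. From this Buffoni, Dancer $\&$ Toland \cite{BDT1,BDT2} deduced the existence of subharmonic bifurcations on deep water. Kozlov \cite{Ko1} did the same for rotational flows of finite depth, under assumptions on the limit of the branch, and in \cite{Ko2} he related the first subharmonic bifurcations to spectral problems on a half-period. These works concern periodic waves. Dyachenko, Marangell $\&$ Pelinovsky \cite{DMP} recently derived normal forms for the stability spectra of steep Stokes waves, at bifurcation points located numerically.

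We know of no existence proof for generalized solitary waves in this problem. There are two obstacles. The relevant Stokes waves are far from the uniform stream, so their spectra are not known. Moreover, at infinite depth there is no spectral gap on which to base a centre manifold reduction.

In this paper we prove that the fold exists and that subharmonic bifurcation begins exactly there (Theorem \ref{Tonset}). We then prove that a family of generalized solitary waves bifurcates from it (Theorem \ref{Tmain}). We do not treat vorticity or finite depth, and we make no claim about the chaotic waves also predicted in \cite{BM}.

\subsection{The method}

We follow the Morse index along the branch, as in \cite{BDT2,Ko1}, but on the level sets of the flow force. At the first point where this constrained index changes, a count of nodal domains shows that the branch has a fold and that no other branch of Stokes waves crosses it. Up to this point the second variation on a half-period is nonnegative under two linear constraints. Every Floquet solution satisfies these constraints, and this excludes all nontrivial real Floquet exponents.

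Near the fold we let the wavelength vary slowly and use conservation of the flow force to determine it. Formal modulation theory predicts the Korteweg--de Vries equation at a critical point of a conserved flux (Bridges \cite{Br}). On deep water the induced mean flow produces a stronger, nonlocal term, as in Dysthe's equation \cite{Dy}, and an exact identity shows that its coefficient is not zero. The limit equation is therefore of Benjamin--Ono type. Its ground state is nondegenerate by the method of Frank $\&$ Lenzmann \cite{FL}, whatever the order of the fold. We perturb from this ground state, in the spirit of Friesecke $\&$ Pego \cite{FP}.

\subsection{Formulation of the problem}

We choose units in which gravity and the speed of the stream at great depth equal $1$. The fluid is the image of the half-plane $\{\xi+i\tau:\tau<0\}$ under a conformal map $z=x+iy$ with $z'\to1$ as $\tau\to-\infty$. The complex velocity is $1/z'$, and $\eta(\xi)=y(\xi,0)$ is the elevation.

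Let $\Hh$ be the Hilbert transform, with symbol $-i\operatorname{sgn}\mu$, and let $|D|=\Hh\partial$. For $\eta$ with finite $C^{1,\alpha}(\R)$ norm,
$$
|D|\eta(\xi)=\frac1\pi\,{\rm p.v.}\!\int\frac{\eta(\xi)-\eta(\xi')}{(\xi-\xi')^2}\,d\xi' ,
$$
and $|D|\eta+i\eta'$ extends to a bounded holomorphic function in the half-plane which tends uniformly to zero as $\tau\to-\infty$. We have $z'=1+|D|\eta+i\eta'$, and Bernoulli's condition is $(1-2\eta)|z'|^2=1$. We use Babenko's equation \cite{Ba}
\begin{equation}\label{Bab}
\mathcal B(\eta):=(1-\eta)|D|\eta-\tfrac12|D|\eta^2-\eta=0 .
\end{equation}
With $F=1+|D|(\eta^2-\eta)+i(\eta^2-\eta)'$, every $\eta$ satisfies
\begin{equation}\label{RH}
(1-2\eta)|z'|^2=Fz'+2z'\mathcal B(\eta).
\end{equation}
If \eqref{Bab} holds, the bounded holomorphic function $Fz'$ is real on the boundary and hence equals $1$. So Bernoulli's condition holds and $z'\ne0$. If also $\inf\Re z'>0$, then $z$ is univalent, and we have a steady wave without stagnation points whose surface is a graph $y=Y(x)$.

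A wave of wavelength $2\pi\lambda$ has the form $\eta(\xi)=U(\xi/\lambda)$, where $U(s)$ has period $2\pi$ and
\begin{equation}\label{per}
(1-U)|D|U-\tfrac12|D|U^2=\lambda U .
\end{equation}
We extend $W=\lambda+|D|U+iU'$ holomorphically in $\zeta=s+i\tau$ and put $w=\lambda/W$. On the boundary $(1-2U)|W|^2=\lambda^2$. Mean values are denoted by $\av{\cdot}$, and $\av{f,g}=\av{f\bar g}$. We set
$$
S=\tfrac12\av{U^2},\qquad m=\av U=-\lambda^{-1}\av{U|D|U}.
$$
Thus $m<0<S$ for a non-constant wave. Physically, $S$ is the amount by which the flow force falls short of that of the uniform stream.

\subsection{The branch of Stokes waves}

The Fr\'echet derivative of \eqref{per} is the self-adjoint operator
$$
L\phi=(1-U)|D|\phi-|D|(U\phi)-\phi|D|U-\lambda\phi .
$$
It differs from $(1-2U)|D|$ by an operator of order zero. Let $\iota$ be the number of its negative eigenvalues on even $2\pi$-periodic functions. The following is proved in \cite{BDT1,BDT2}; see also \cite{BT}.

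\begin{theorem}\label{TBDT}
There is a continuous curve $(\lambda(t),U(t))$, $t\ge0$, of solutions of \eqref{per}, which bifurcates from $(1,0)$ in the direction $\cos s$. For $t>0$ the function $U$ is smooth and even, $U'<0$ on $(0,\pi)$, $1-2U>0$ and $\Re W>0$. The index $\iota$ is unbounded along the curve.
\end{theorem}

We only need a piece of this curve joining $(1,0)$ to a point with $\iota\ge3$. A path contains an arc with the same ends, so we may assume that the parametrization is injective.

\section{Bifurcation analysis}

\subsection{A constrained Morse index}

By \eqref{per}, $L1=-2|D|U-\lambda$ and $LU=\lambda U-|D|U$. Hence
\begin{equation}\label{L1}
L(1-2U)=-\lambda(1+2U).
\end{equation}
Let $\iota_0$ be the Morse index of $\av{L\phi,\phi}$ on even functions with $\av{U\phi}=0$. Clearly $\iota-1\le\iota_0\le\iota$. The function $\phi=2S-mU$ satisfies the constraint, and $\av{L\phi,\phi}=\lambda(m^3-2Sm^2-4S^2)<0$. So $\iota_0\ge1$ for all $t>0$.

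Suppose that $L$ is invertible on even functions. Then the nearby even solutions form an analytic family $U(\cdot;\lambda)$. Denoting $\partial_\lambda$ by a dot, we have $L\dot U=U$ and $\dot S=\av{U,L^{-1}U}$. The usual formula for the index on a hyperplane gives
\begin{equation}\label{ind}
\iota_0=\iota-1\ \text{ if }\dot S\le0,\qquad \iota_0=\iota\ \text{ if }\dot S>0 .
\end{equation}

\subsection{The spectral problem on a half-period}

We recall Plotnikov's transformation \cite{Pl,BDT2}. Let a holomorphic function $Z_1$ be a variation of the conformal map, so that $U$ varies by $\Im Z_1$ and $W$ by $Z_1'$. Put $p=\Im(Z_1/W)$. Since $(\log|W|)'=U'/(1-2U)$, the variation of $(1-2U)|W|^2$ is
\begin{equation}\label{var}
2\lambda^2(p_\tau-Vp),\qquad V=(\arg W)'+\frac{\Re W}{1-2U}.
\end{equation}
For periodic $\phi$, take for $Z_1$ the bounded extension of $\Hh\phi+i\phi$, and write $p=\mathcal P\phi$. The map $\mathcal P$ is invertible and preserves parity. Letting $\tau\to-\infty$ gives $\av{\mathcal P\phi}=\av\phi/\lambda$.

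Linearize \eqref{RH}, multiply by $\tilde Z_1/W$, where $\tilde Z_1$ corresponds to a second function $\tilde\phi$, and average the imaginary part. The holomorphic term drops out, and we obtain
\begin{equation}\label{Plot}
\av{L\phi,\tilde\phi}=\lambda^2\av{(|D|-V)\mathcal P\phi,\mathcal P\tilde\phi}.
\end{equation}
The same computation applies to the real parts of functions of the form $e^{i\mu s}\times$(periodic), so \eqref{Plot} holds for such functions too.

Let $\Omega=(0,\pi)\times(-\infty,0)$ and $\mathcal E=\{p\in H^1_{loc}(\overline\Omega):\nabla p\in L^2(\Omega)\}$. On $\mathcal E$ consider the form
$$
\fa(p,\tilde p)=\int_\Omega\nabla p\cdot\nabla\tilde p\,dsd\tau-\int_0^\pi Vp\tilde p\big|_{\tau=0}\,ds .
$$
Harmonic extension minimizes the Dirichlet integral. Hence by \eqref{Plot} the form $\fa$ has Morse index $\iota$, and its kernel is the image under $\mathcal P$ of the even kernel of $L$.

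The odd function $U'$ lies in the kernel of $L$, and $p_0=\mathcal PU'=-\Im w$ equals $\lambda U'/|W|^2$ on the surface. So $p_0$ is negative in $\Omega$, vanishes on the two sides and decays exponentially. By Hopf's lemma $\partial_sp_0$ has a strict sign on each side. Put
$$
\ell_j(p)=\int_{-\infty}^0(p\,\partial_sp_0)(j,\tau)\,d\tau,\qquad j=0,\pi .
$$
Green's formula gives
\begin{equation}\label{p0}
\fa(p_0,\cdot)=\ell_\pi-\ell_0,\qquad \ell_0(p_0)=\ell_\pi(p_0)=0 .
\end{equation}

\begin{lemma}\label{Lstretch}
Let $\phi$ be even and periodic, and let $L\phi=\kappa U$ with $\kappa\in\R$. Then there is $p\in\mathcal E$, equal to $\mathcal P\phi$ if $\kappa=0$, such that
$$
\fa(p,\cdot)=-\frac{\pi\kappa}{\lambda}\,\ell_\pi,\qquad \ell_0(p)=\ell_\pi(p)=-\frac1\lambda\av{U\phi}.
$$
\end{lemma}

\begin{proof}
Let $Z_1$ be $\kappa\zeta$ plus the bounded extension of $\Hh\phi+i\phi$. The pair $(\phi,\kappa)$ solves the linearization of \eqref{per} in $(U,\lambda)$. By the argument following \eqref{RH}, the variation of $(1-2U)|W|^2$ is then $2\lambda\kappa$. By \eqref{var} the harmonic function
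$$
p=\Im\Big(\frac{Z_1}W-\frac{\kappa\zeta}\lambda\Big)=\mathcal P\phi-\frac\kappa\lambda\big(sp_0+\tau(1-\Re w)\big)
$$
satisfies $p_\tau=Vp$ on the surface. It is even about $s=0$, and $p+\pi\kappa\lambda^{-1}p_0$ is even about $s=\pi$. This gives the formula for $\fa(p,\cdot)$. Applying it to $p_0$ and using \eqref{p0}, we get $\ell_0(p)=\ell_\pi(p)$.

By Bernoulli's condition, $\Im(W-2\lambda+\lambda^2/W)=2UU'$ on the surface. The variation $H=(1-w^2)Z_1'+2\kappa(w-1)$ therefore satisfies $\Im H=2(U\phi)'$ there. The harmonic function $\Im\int_{-i\infty}^\zeta H$ is periodic and vanishes at infinity, so its boundary value is $2U\phi-2\av{U\phi}$.

On the line $s=0$ the function $w$ is real, $Z_1=i(\lambda p+\kappa\tau)/w$ and $w_\tau=\partial_sp_0$. At the crest $1-w^2=2U$. Integration by parts along this line gives
$$
\int_{-\infty}^0H\,d\tau=2U(0)\phi(0)+2\int_{-\infty}^0\big(w_\tau(\lambda p+\kappa\tau)+\kappa(w-1)\big)d\tau=2U(0)\phi(0)+2\lambda\ell_0(p).
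$$
Hence $\lambda\ell_0(p)=-\av{U\phi}$.
\end{proof}

\begin{lemma}\label{Lnodal}
Let $\iota\le2$. If $\phi$ is even and periodic, $L\phi=0$ and $\av{U\phi}=0$, then $\phi=0$.
\end{lemma}

\begin{proof}
Suppose that $p=\mathcal P\phi\ne0$. By \eqref{L1} we have $\av\phi=0$, so $\av p=0$. Taking $Z_1=i$ in \eqref{var} gives $(|D|-V)\Re w=-\lambda/(1-2U)$, so also $\av{p/(1-2U)}=0$. Since $U$ is strictly monotone on $(0,\pi)$, these two relations force $p$ to change sign at least twice on the top of $\Omega$.

By Lemma \ref{Lstretch}, $\ell_0(p)=\ell_\pi(p)=0$. On the sides of $\Omega$ we have $p_s=0$, so $p$ cannot vanish identically there. Hence $p$ changes sign on each side. Finally, $p$ has mean zero on every horizontal line, so it changes sign on each of them.

For large $h$, then, $p$ changes sign at least five times around the boundary of $(0,\pi)\times(-h,0)$. The number of changes around a closed curve is even, so there are at least six. By the Jordan curve theorem $p$ has at least four nodal domains in this rectangle. For $\tau\le-h$ we have $p=ce^{j\tau}(\cos js+o(1))$ in $C^1$, with $c\neq0$ and $j\ge1$. The nodal set there consists of $j$ disjoint curves going to infinity, so no two of these domains join below the rectangle.

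Thus $p$ has four nodal domains $\Omega_1,\dots,\Omega_4$ in $\Omega$. The form $\fa$ vanishes on the span of the functions $p1_{\Omega_k}$. Some nonzero combination of the first three is $\fa$-orthogonal to a maximal negative subspace, because that subspace has dimension at most two. This combination lies in the kernel of $\fa$, so it is harmonic in $\Omega$. But it vanishes on $\Omega_4$, a contradiction.
\end{proof}

\subsection{The first extremum of the flow force}

\begin{proposition}\label{Pfold}
There is $t_*>0$ such that $\iota_0=1$ and $S$ is strictly increasing on $(0,t_*]$, and $S$ has a strict local maximum at $t_*$. At $t_*$ the operator $L$ is invertible on even functions and $\iota=2$. Near $\lambda_*=\lambda(t_*)$,
\begin{equation}\label{fold}
S(\lambda)=S(\lambda_*)-a(\lambda-\lambda_*)^n+O(|\lambda-\lambda_*|^{n+1}),\qquad a>0,\quad n\ge2\text{ even},
\end{equation}
and $t<t_*$ corresponds to $\lambda>\lambda_*$. Moreover $\dot m(\lambda_*)>0$.
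\end{proposition}

\begin{proof}
For small $t$ the operator $L$ is close to $|D|-1$ and the direction of $U$ is close to that of $\cos s$. So $\iota_0=1$ there. Let $t_*$ be the supremum of those $t$ for which $\iota_0=1$ on $(0,t]$. It is finite by Theorem \ref{TBDT}, and $\iota_0=1$ at $t_*$ by lower semicontinuity.

Call $t\in(0,t_*]$ regular if the system $L\phi=\kappa U$, $\av{U\phi}=0$ has no nonzero even solution. Near a regular point $S$ is an analytic coordinate on the set of even solutions, by the implicit function theorem, and $\iota_0$ is constant. In particular $t_*$ is not regular.

At a point which is not regular, Lemma \ref{Lnodal} gives $\kappa\ne0$. An even function $\phi_1$ with $L\phi_1=0$ then satisfies $\kappa\av{U\phi_1}=\av{\phi,L\phi_1}=0$, so $\phi_1=0$ by the same lemma. Hence $L$ is invertible on even functions, $\lambda$ is an analytic coordinate, and $\dot S=0$.

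The solution set is therefore an analytic arc near each point of $(0,t_*]$. If $S$ were constant on a subarc, it would be constant on $(0,t_*]$. This is impossible, as $S>0$ and $S\to0$ when $t\to0$. By \eqref{ind}, $\iota_0$ takes different values on the two sides of a non-regular point exactly when $\dot S$ changes sign. This does not happen for $t<t_*$, so $S$ is strictly increasing on $(0,t_*]$. It does happen at $t_*$. Then \eqref{ind} shows that $\iota=2$ and that $\dot S<0$ just before $t_*$, which gives \eqref{fold} and the statement about $\lambda$.

Finally, pairing \eqref{L1} with $\dot U$ gives $m-4S=-\lambda(\dot m+2\dot S)$. So $\dot m(\lambda_*)=(4S-m)/\lambda_*>0$.
\end{proof}

\section{Subharmonic bifurcations}

For $\mu\in\R$ let $L_\mu=e^{-i\mu s}Le^{i\mu s}$, acting on $2\pi$-periodic functions. It is obtained from $L$ by replacing $|D|$ with $|D+\mu|$. Hence $L_\mu-L_{\mu'}$ is bounded on each Sobolev space, with norm $O(|\mu-\mu'|)$.

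\subsection{Absence of real Floquet exponents}

\begin{lemma}\label{Lpos}
For $0<t\le t_*$ the form $\fa$ is nonnegative on $\mathcal E_0=\{p\in\mathcal E:\ell_0(p)=\ell_\pi(p)=0\}$.
\end{lemma}

\begin{proof}
Suppose that $p\in\mathcal E_0$ and $\fa(p,p)<0$. By \eqref{p0}, $\fa(p_0,p_0)=\fa(p_0,p)=0$, and $p_0$ is not in the kernel of $\fa$. A small perturbation of $p_0$ is therefore a negative vector which is $\fa$-orthogonal to $p$. So $\iota\geq2$, and $\iota=2$ because $\iota_0=1$.

If $L$ had an even null vector $\phi_1$, then $\av{U\phi_1}\ne0$ by Lemma \ref{Lnodal}. Projecting the negative space along $\phi_1$ onto $\{\av{U\phi}=0\}$ would give $\iota_0=2$. So $L$ is invertible on even functions, and $\dot S\le0$ by \eqref{ind}.

Let $p_1$ be the function of Lemma \ref{Lstretch} for $\phi=\dot U$, $\kappa=1$. Then
$$
\fa(p_1,p_1)=\pi\lambda^{-2}\dot S\le0,\qquad\fa(p_1,p_0)=\fa(p_1,p)=0 .
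$$
The functions $p_0,p_1$ are independent, since $\ell_0,\ell_\pi$ are. Their span does not contain $p$, since $p$ is $\fa$-orthogonal to it and $\fa(p,p)\neq0$. So $\fa\le0$ on a space of dimension three. This is impossible for a nondegenerate form of index two.
\end{proof}

\begin{proposition}\label{PFloq}
For $0<t\le t_*$ the operator $L_\mu$ is invertible for every $\mu\notin\mathbb Z$, and the odd kernel of $L$ is spanned by $U'$. At $t_*$ each $L_\mu$ has exactly two negative eigenvalues.
\end{proposition}

\begin{proof}
Let $L_\mu\phi=0$ with $\mu\notin\mathbb Z$, and put $p=\mathcal P(e^{i\mu s}\phi)$. Then $p$ is harmonic, decays exponentially, and satisfies $p_\tau=Vp$ on the surface. By Green's formula the integral
$$
\int_{-\infty}^0(p\,\partial_sp_0-p_0\,\partial_sp)\,d\tau
$$
does not depend on $s$. It is multiplied by $e^{2\pi i\mu}\neq1$ over a period, so it is zero. Hence the real and imaginary parts of $p$ and of $\check p(s,\tau)=p(-s,\tau)$ belong to $\mathcal E_0$.

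Green's formula over a full period gives $\fa(p,\bar p)+\fa(\check p,\bar{\check p})=0$. By Lemma \ref{Lpos} both terms vanish, and $\fa(p,\cdot)=0$ on $\mathcal E_0$. So there are constants $c_0,c_\pi$ with $\partial_sp=c_j\partial_sp_0$ on $s=j$. Then $p-c_jp_0$ is even about $s=j$, and
$$
(e^{2\pi i\mu}-1)p(s,\tau)=p(s+2\pi,\tau)-p(s,\tau)=2(c_\pi-c_0)p_0(s,\tau).
$$
Thus $p$ is periodic, and so $p=0$.

If $\phi$ is an odd periodic null vector of $L$, then $p=\mathcal P\phi\in\mathcal E_0$ and $\fa(p,p)=0$. As before $p-c_0p_0$ is even, so it vanishes.

For any $\mu$, the two conditions $\ell_0(p)=\ell_\pi(p)=0$ make the form \eqref{Plot} nonnegative, by Lemma \ref{Lpos} applied to $p$ and $\check p$. So $L_\mu$ has at most two negative eigenvalues. At $t_*$ it has two for $\mu=0$, hence for small $\mu$, and hence for all $\mu$ by invertibility.
\end{proof}

\subsection{The onset of subharmonic bifurcation}

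A point of the branch is a \emph{subharmonic bifurcation point of order $M$} if it is a limit of solutions of \eqref{per} which have period $2\pi M$ but not $2\pi$. We use the bifurcation theorem for potential operators \cite[Theorem II.7.3]{Ki}, as in \cite{Ko1}. It says that if the self-adjoint Fredholm linearization along a curve of solutions is invertible on both sides of a point, with different Morse indices, then bifurcation occurs at that point.

\begin{theorem}\label{Tonset}
There is no subharmonic bifurcation point of any order in $(0,t_*]$. For every sufficiently large $M$ there is one of order $M$ at some $t_M>t_*$, and $t_M\to t_*$ as $M\to\infty$.
\end{theorem}

\begin{proof}
Write a $2\pi M$-periodic function as $u_1+u_2$, where $u_1$ is the average of its translates by multiples of $2\pi$. For $t\le t_*$ the operator $L$ is invertible on the space of the $u_2$, by Proposition \ref{PFloq}. The corresponding component of \eqref{per} is solved by $u_2=0$ for every $u_1$. By the implicit function theorem it has no other small solution. This proves the first statement.

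Fix $\lambda_1<\lambda_*$ so close to $\lambda_*$ that the following hold on $[\lambda_1,\lambda_*]$: the kernel of $L$ is spanned by $U'$, the operator $L_{1/2}$ is invertible, and every $L_\mu$ has at least two negative eigenvalues. We may also assume $\dot S(\lambda_1)>0$. For $|\mu|<1$, equation \eqref{per} gives
$$
L_\mu U'=i\mu\big((1-U)|D|U-\tfrac12|D|U^2\big)=i\mu\lambda U .
$$
By second order perturbation theory, the eigenvalue of $L_\mu$ near zero is
$$
-\mu^2\lambda^2\dot S/\av{U'^2}+O(|\mu|^3).
$$
So at $\lambda_1$ the operator $L_{1/M}$ has three negative eigenvalues if $M$ is large.

On even $2\pi M$-periodic functions $L$ is the direct sum of the even part of $L_0$, the operators $L_{j/M}$ with $0<j<M/2$, and, for even $M$, the even part of $L_{1/2}$. This sum is invertible at $\lambda_*$, and its Morse index is larger at $\lambda_1$ than at $\lambda_*$. By analyticity it degenerates at only finitely many points between, and the index changes at one of them. Bifurcation occurs there. The new solutions are not $2\pi$-periodic, since $L$ is invertible on even $2\pi$-periodic functions. As $\lambda_1$ can be taken arbitrarily close to $\lambda_*$, the theorem follows.
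\end{proof}

\section{Equation for modulated waves}

From now on $U_*=U(\cdot;\lambda_*)$, and $L$, $\dot U$ and $\dot m$ are evaluated at $\lambda_*$. We write $\|\cdot\|$ for the norm of $L^2(\R)$. For small $\eps>0$ put
$$
b=\dot m^2,\qquad\lambda_0=\lambda_*+\eps,\qquad\delta=a\eps^{n-1}/b,\qquad N=\eps\delta^{1/2}.
$$
Let $\nu>0$ be small, and let $\Pi$ be the Fourier projection onto frequencies in $[-\nu,\nu]$. We consider real even functions $r$ with
\begin{equation}\label{adm}
r=\Pi r,\qquad\|r'\|+\delta\|r\|\le C_0N ,
\end{equation}
where $C_0$ is fixed in Section 5. Then $\|r\|_\infty\le C\eps$. By Bernstein's inequality, each further derivative of $r$ gains a factor $\nu$ in $L^2$ and in $L^\infty$.

Constants $C$, and those implied by $O(\cdot)$, do not depend on $\nu$, $\eps$ or $r$. The symbol $o(\cdot)$ refers to $\eps\to0$ with $\nu$ fixed, uniformly in $r$. We always take $\eps$ small depending on $\nu$.

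\subsection{Change of variable}

Put $\rho=\lambda_0+r$ and $X(s)=\int_0^s\rho$. We look for $\eta$ in the form $\eta(X(s))=u(s)$. Then
\begin{equation}\label{Teq}
\rho\,\mathcal B(\eta)\circ X=(1-u)Tu-\tfrac12Tu^2-\rho u,\qquad Tu=\rho\,\big(|D|(u\circ X^{-1})\big)\circ X .
\end{equation}
For a smooth function $G(s,\lambda)$ of period $2\pi$ in $s$, write $G^\rho(s)=G(s,\rho(s))$ and $\dot G=\partial_\lambda G(\cdot,\lambda_*)$.

\begin{lemma}\label{LT}
We have $T=|D|-K$, where $\|K\|_{L^2\to H^1}\le C\eps$. Moreover
$$
TG^\rho=(|D|G)^\rho+r'\,\Hh\dot G+\av{\dot G}\,|D|r+o(N)\quad\text{in }H^1(\R).
$$
\end{lemma}

\begin{proof}
With $h=s_2-s_1$, let
$$
\Gamma(s_1,s_2)=\frac{X(s_2)-X(s_1)}{h}=\int_0^1\rho(s_1+\vartheta h)\,d\vartheta,\qquad k=\frac1\pi\partial_1\partial_2\log\Gamma .
$$
Changing variables in the integral for $|D|$ gives
$$
Tu(s_1)=|D|u(s_1)+\int k(s_1,s_2)\big(u(s_1)-u(s_2)\big)\,ds_2 .
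$$
Since $\partial_1\log\Gamma\to0$ as $|s_2|\to\infty$, we have $\int k\,ds_2=0$. So $K$ is the integral operator with kernel $k$.

We have $\partial_1^j\partial_2^l\Gamma=\int_0^1(1-\vartheta)^j\vartheta^lr^{(j+l)}(s_1+\vartheta h)\,d\vartheta$ for $j+l\ge1$. We may integrate by parts in $\vartheta$ once, and twice if $j,l\ge1$. Take norms in $s_1$ with $h$ fixed, and put $\varpi(h)=(1+|h|)^{-1}(1+\delta|h|)^{-1}$. Then \eqref{adm} gives
\begin{equation}\label{Gam}
\begin{aligned}
\|\partial_1^j\partial_2^l\Gamma\|&\le\frac{CN}{1+\delta|h|},&\|\partial_1^j\partial_2^l\Gamma\|_\infty&\le\frac{C\eps}{1+|h|}&&(j+l\ge1),\\
\|\partial_1^j\partial_2^l\Gamma\|&\le CN\varpi(h),&\|\partial_1^j\partial_2^l\Gamma\|_\infty&\le\frac{C\eps}{1+h^2}&&(j,l\ge1).
\end{aligned}
\end{equation}
Split $k=k_1+k_2$, where
$$
\pi k_1=\lambda_0^{-1}\partial_1\partial_2\Gamma,\qquad
\pi k_2=(\Gamma^{-1}-\lambda_0^{-1})\,\partial_1\partial_2\Gamma-\Gamma^{-2}\,\partial_1\Gamma\,\partial_2\Gamma .
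$$
For $j=0,1$ it follows that
$$
|\partial_1^jk|\le C\eps(1+h^2)^{-1},\qquad\|\partial_1^jk\|\le CN\varpi(h),\qquad\|\partial_1^jk_2\|\le C\eps N\varpi(h).
$$
The first bound gives the estimate for $\|K\|$.

As a function of $s_2$, the kernel $k_1$ has integral zero and spectrum in $[-\nu,\nu]$. So it annihilates $2\pi$-periodic functions. Write $G^\rho$ as $G(\cdot,\lambda_0)$ plus a function bounded by $C\eps$. Minkowski's inequality gives
$$
\|KG^\rho\|_{H^1}\le C\eps N\int\varpi\,dh\le C\eps N|\log\delta|=o(N).
$$

It remains to compute $|D|G^\rho$. Expand $G=\sum G_j(\lambda)e^{ijs}$. We have $|D|(ge^{ijs})=e^{ijs}(|j|g+m_j(D)g')$, where $m_j(\mu)=(|\mu+j|-|j|)/(i\mu)$. Here $|m_j|\le1$, $m_0(D)=\Hh$, and $m_j=-i\operatorname{sgn}j$ on $[-1,1]$ for $j\ne0$. Also $(G_j(\rho))'=\dot G_jr'+O(\eps N)$ in $H^1$, with constants decreasing rapidly in $j$. Summing over $j$ completes the proof.
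\end{proof}

Call a real even Schwartz function $\chi$ an \emph{averaging kernel} if $\hat\chi=1$ near $0$ and $\operatorname{supp}\hat\chi\subset\{|\mu|<1/(2\lambda_*)\}$. Put $\chi_*(h)=\lambda_*\chi(\lambda_*h)$ and
\begin{equation}\label{Achi}
A_\chi g(s)=\big(\chi*(g\circ X^{-1})\big)(X(s))=\int\chi\big(h\Gamma(s,s+h)\big)\rho(s+h)g(s+h)\,dh .
\end{equation}

\begin{lemma}\label{LA}
We have $\|A_\chi g-\chi_**g\|\le C\eps\|g\|$ and $\|A_\chi G^\rho-\av G(\rho)\|\le C(\nu+\eps)N$.
\end{lemma}

\begin{proof}
The kernel in \eqref{Achi} differs from $\chi_*(h)$ by at most $C\eps(1+h^2)^{-1}$. This gives the first bound.

For the second, write $\rho(s+h)=\rho(s)+\alpha_1$ and $\Gamma(s,s+h)=\rho(s)+\alpha_2$. Then $|\alpha_j|\le C\eps$ and $\|\alpha_j\|\le C|h|N$. Up to errors of norm $Ch^2\nu N$, we have $\alpha_1=hr'(s)$ and $\alpha_2=hr'(s)/2$.

Expand the integrand of $A_\chi G^\rho$ in $\alpha_1,\alpha_2$ by Taylor's formula. The coefficients decay rapidly in $h$, so the quadratic remainder contributes $O(\eps N)$. The term of order zero is $\av G(\rho(s))$. Up to $O(\nu N)$, the terms of order one are $r'(s)$ times integrals of $h\chi(h\rho(s))$ and $h^2\chi'(h\rho(s))$ against periodic functions of $h$. These integrals vanish, because $\hat\chi$ is constant near each point $j/\rho(s)$, $j\in\mathbb Z$.
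\end{proof}

\subsection{Solvability of an auxiliary problem}

\begin{lemma}\label{Llin}
For small $\nu$ and every $f\in H^1(\R)$, the problem
$$
Lv+\sigma U_*'=f,\qquad\Pi(U_*'v)=0
$$
has a unique solution $(v,\sigma)\in H^2\times\Pi L^2$, and its norm is at most $C_\nu\|f\|_{H^1}$. If $f=gG$, where $g\in\Pi L^2$ and $G$ is a fixed smooth periodic function, then
$$
\|v\|_{H^2}+\|\sigma\|\le C\|g\|,\qquad\|\Pi(U_*v)-\av{\dot UG}g\|\le C\nu\|g\| .
$$
\end{lemma}

\begin{proof}
Use the Bloch decomposition $f_\mu(s)=\sum_j\hat f(\mu+j)e^{ijs}$, $|\mu|\le1/2$. For $|\mu|>\nu$ the problem is $L_\mu v_\mu=f_\mu$. By Proposition \ref{PFloq} and compactness, the inverses are bounded uniformly for $\nu\le|\mu|\le1/2$. For $|\mu|\le\nu$ the problem is
\begin{equation}\label{bord}
L_\mu v_\mu+\hat\sigma(\mu)U_*'=f_\mu,\qquad\av{U_*'v_\mu}=0 .
\end{equation}
It is invertible at $\mu=0$, where the kernel of $L$ is spanned by $U_*'$. So it is invertible for small $\mu$, and the inverse is Lipschitz in $\mu$.

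If $f=gG$, then $f_\mu=\hat g(\mu)G$ and only \eqref{bord} occurs. The solution $v_0$ of \eqref{bord} with $\mu=0$ and right-hand side $G$ satisfies $\av{U_*v_0}=\av{\dot U\,Lv_0}=\av{\dot UG}$, since $\dot U$ is even. The Fourier transform of $U_*v$ at $\mu$ is $\av{U_*v_\mu}$, and the last estimate follows.
\end{proof}

We now put $u=U^\rho+v$ and solve
\begin{equation}\label{aux}
(1-u)Tu-\tfrac12Tu^2-\rho u+\sigma U_*'=0,\qquad\Pi(U_*'v)=0 .
\end{equation}

\begin{proposition}\label{Paux}
Problem \eqref{aux} has a unique solution $(v,\sigma)\in H^2\times\Pi L^2$ with $\|v\|_{H^2}+\|\sigma\|\le\eps$. The function $v$ is even, $\|v\|_{H^2}\le CN$, and
\begin{equation}\label{Uv}
\Pi(U_*v)=-b|D|r+O(\nu N)+o(N)\quad\text{in }L^2 .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{LT} to $U$ and $U^2/2$, and use \eqref{per} and $\dot S(\lambda_*)=0$. For $v=0$ and $\sigma=0$, the left-hand side of the first equation in \eqref{aux} equals
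$$
r'G_1+(|D|r)G_2+o(N),\qquad G_1=(1-U_*)\Hh\dot U-\Hh(U_*\dot U),\quad G_2=\dot m(1-U_*).
$$
By Lemma \ref{LT} again, the part linear in $v$ differs from $L$ by $O(\eps)$ as an operator from $H^2$ to $H^1$. The rest is $-vTv-\frac12Tv^2$, a bounded quadratic map between these spaces.

Since $N=o(\eps)$, Lemma \ref{Llin} and the contraction principle give a unique solution in the ball of radius $\eps$. It differs by $o(N)$ from the solution of the linear problem with $f=-r'G_1-(|D|r)G_2$. Now $\av{\dot UG_1}=0$, because $G_1$ is odd, and $\av{\dot UG_2}=\dot m(\dot m-\dot S)=b$. So Lemma \ref{Llin} gives the estimates. Evenness follows from uniqueness.
\end{proof}

\subsection{Conservation of the flow force}

It remains to choose $r$ so that $\sigma=0$. Fix averaging kernels $\chi,\chi_1$ such that $\hat\chi_1=1$ on an open interval containing $\operatorname{supp}\hat\chi$. We take $\nu$ so small that $\hat\chi_*=1$ on $[-\nu,\nu]$. Let $u$ be given by Proposition \ref{Paux}, and let $\eta=u\circ X^{-1}$.

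\begin{proposition}\label{Pflux}
There is a unique even function $\Phi\in L^2(\R)$ with $\Phi'=-\chi*(\eta'\mathcal B(\eta))$. It satisfies
\begin{equation}\label{red}
\Pi(\Phi\circ X)=\Pi\big(S(\rho)-S(\lambda_0)\big)-b|D|r+O(\nu N)+o(N)\quad\text{in }L^2 .
\end{equation}
If $\Pi(\Phi\circ X)=0$, then $\mathcal B(\eta)=0$.
\end{proposition}

\begin{proof}
Put $\beta=\eta-\eta^2$, $f=|D|\eta+i\eta'$ and $g=|D|\beta+i\beta'$. Then
$$
2\eta'\mathcal B(\eta)=\Im(fg)-(\eta^2)' .
$$
The bounded functions $f$ and $g$ have spectrum in $(-\infty,0]$. Hence low frequencies of their product come only from low frequencies of the factors:
$$
\chi*(fg)=\chi*(f_1g_1),\qquad f_1=\chi_1*f,\quad g_1=\chi_1*g .
$$

Let $\eta_1=\chi_1*\eta-m(\lambda_0)$. By Lemma \ref{LA} and Proposition \ref{Paux},
\begin{equation}\label{eta1}
\eta_1\circ X=m(\rho)-m(\lambda_0)+O(N)\quad\text{in }L^2 .
\end{equation}
The spectrum of $\eta_1$ lies in a fixed interval, so $\eta_1$ is reproduced by convolution with a fixed Schwartz function. Therefore \eqref{adm} and \eqref{eta1} give $\|\eta_1'\|+\delta\|\eta_1\|\le CN$, and hence $\|\hat\eta_1\|_{L^1}\le C\eps$. The same bounds hold for $\beta_1$, defined as $\chi_1*\beta$ minus the corresponding constant.

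We have $f_1=|D|\eta_1+i\eta_1'$ and $g_1=|D|\beta_1+i\beta_1'$. Extend them holomorphically and put
$$
q(\xi)=i\int_{-\infty}^0(f_1g_1)(\xi+i\tau)\,d\tau,\qquad\text{so that}\quad q'=f_1g_1 .
$$
Since $|f_1(\xi+i\tau)|\le C\int|\mu|e^{|\mu|\tau}|\hat\eta_1|\,d\mu$, we get
$$
\|q\|\le C\|\hat\eta_1\|_{L^1}\|\beta_1'\|\le C\eps N .
$$
Also $q\in L^1$, because $f_1$ and $g_1$ are square integrable over the half-plane. Define
\begin{equation}\label{Phi}
\Phi=\tfrac12\chi*(\eta^2-\Im q)-S(\lambda_0).
\end{equation}
This function has the required derivative. We have $\frac12u^2=(\frac12U^2)^\rho+U_*v+O(\eps N)$ in $L^2$, so Lemma \ref{LA} gives
$$
\Phi\circ X=S(\rho)-S(\lambda_0)+\chi_**(U_*v)+O((\nu+\eps)N).
$$
Thus $\Phi\in L^2$, and \eqref{red} follows from \eqref{Uv}. A function in $L^2$ is determined by its derivative. So $\Phi$ is unique, and it is even because $\Phi'$ is odd.

By \eqref{Teq} and \eqref{aux},
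\begin{equation}\label{dPhi}
(\Phi\circ X)'=\rho\,A_\chi\big(\rho^{-2}u'U_*'\sigma\big).
\end{equation}
Since $\|u'-U_*'\|_\infty\le C\eps$, Lemma \ref{LA} shows that
$$
\Pi(\Phi\circ X)'=\lambda_*^{-1}\av{U_*'^2}\sigma+O(\eps\|\sigma\|).
$$
If the left-hand side vanishes, then $\sigma=0$, that is, $\mathcal B(\eta)=0$.
\end{proof}

\section{Main theorem}

\subsection{The limit equation}

Put $r(s)=-\eps R(\theta)$ with $\theta=\delta s$. By \eqref{fold} and the choice of $\delta$, the leading terms of \eqref{red} cancel when
\begin{equation}\label{BO}
|D|R=f(R),\qquad f(R)=(R-1)^n-1 .
\end{equation}
For $n=2$ this is the Benjamin--Ono equation, with the soliton $4/(1+4\theta^2)$. We do not determine $n$, and so we treat every even $n$.

We use two known facts. Let $Q$ be bounded with $Q\to0$ at infinity, and let $\varphi\in L^2(\R)$ solve $(|D|+n+Q)\varphi=0$. Then $\varphi=O(\theta^{-2})$ \cite[Lemma C.2]{FLS}. If moreover $\varphi\neq0$ is even and $0$ is the second eigenvalue of the operator, then $\varphi$ changes sign exactly once on $(0,\infty)$ \cite[Section 3]{FL}.

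\begin{lemma}\label{LBO}
Equation \eqref{BO} has a positive even solution $R_0\in H^1(\R)$, strictly decreasing for $\theta>0$, such that $A=|D|-f'(R_0)$ is an isomorphism from the even functions in $H^1$ onto the even functions in $L^2$.
\end{lemma}

\begin{proof}
The polynomial $g(R)=f(R)+nR$ is strictly convex, and $g(0)=g'(0)=0$. So $g(R)/R$ increases strictly from $0$ to $\infty$ for $R>0$. Let $G(R)=\int_0^{R_+}g$. The ratio $Rg/G$ exceeds $2$ on $(0,\infty)$ and has the limits $3$ and $n+1$ at the ends. Hence it is bounded below by a constant larger than $2$.

On $H^{1/2}(\R)$ put
$$
J(R)=\frac12\int R(|D|+n)R-\int G(R),
$$
and minimize $\max_{c>0}J(cR)$ over functions with $R_+\ne0$. Replacing $R$ by the symmetric decreasing rearrangement of $|R|$ does not increase this quantity. Normalize a minimizing sequence so that the maximum is attained at $c=1$. It is then bounded in $H^{1/2}$ and bounded away from zero. Being symmetric decreasing, it is precompact in $L^p$ for $2<p<\infty$. So there is a nonzero minimizer $R_0$.

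This function minimizes $J$ on the manifold $J'(R)R=0$, and $J''(R_0)(R_0,R_0)<0$. Hence it solves \eqref{BO}, and $A$ has exactly one negative eigenvalue. We have $R_0=(|D|+n)^{-1}g(R_0)$, and the kernel of this resolvent is positive and strictly decreasing in $|\theta|$. So $R_0$ is smooth, positive and strictly decreasing for $\theta>0$.

The operator $A$ is Fredholm of index zero. Suppose that $A\varphi=0$ with $\varphi\ne0$ even. By the facts quoted above, $\varphi$ and $R_0'$ are $O(\theta^{-2})$, and $\varphi$ changes sign at exactly one point $\theta_0>0$. Put $y=R_0-1$. We have
$$
A1=-ny^{n-1},\qquad A(\theta R_0')=y^n-1,\qquad AR_0=y^n-1-n(y^n+y^{n-1}).
$$
The function $\varphi$ is orthogonal to all three right-hand sides; for the first we use $\varphi\in L^1$. Hence it is orthogonal to $1$ and to $y^{n-1}$. Since $n-1$ is odd, $y^{n-1}-y(\theta_0)^{n-1}$ changes sign on $(0,\infty)$ exactly at $\theta_0$. It cannot be orthogonal to $\varphi$, a contradiction.
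\end{proof}

\subsection{Main result}

Recall that $\lambda_*$, $a$ and $n$ are given by Proposition \ref{Pfold}, and that $b=\dot m(\lambda_*)^2>0$.

\begin{theorem}\label{Tmain}
Let $\eps>0$ be sufficiently small, and let $Y_0$ be the profile of the Stokes wave on the branch near $t_*$ with wavelength $2\pi(\lambda_*+\eps)$. Then there is a steady irrotational gravity wave on deep water, with the same speed and without stagnation points, whose profile $y=Y(x)$ is even and not periodic. For some $x_0\in\R$,
\begin{equation}\label{asym}
|Y(x)-Y_0(x\mp x_0)|+|Y'(x)-Y_0'(x\mp x_0)|\to0\quad\text{as }x\to\pm\infty .
\end{equation}
With $\delta=a\eps^{n-1}/b$, the wave is given by
$$
\eta(X(s))=U\big(s;X'(s)\big)+v(s),\qquad X'(s)=\lambda_*+\eps-\eps R(\delta s),
$$
where $\|v\|_{H^2}=O(\eps\delta^{1/2})$ and $\|R-R_0\|_{H^1}\to0$ as $\eps\to0$.
\end{theorem}

\subsection{Proof}

\emph{Step 1. Solution of the reduced equation.}
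Let $R$ be even with $\|R-R_0\|_{H^1}\le1$. Let $\tilde R$ be its projection onto frequencies in $[-\nu/\delta,\nu/\delta]$. Then $r(s)=-\eps\tilde R(\delta s)$ satisfies \eqref{adm} with $C_0=2\|R_0\|_{H^1}+2$. Define $\Psi(R)\in L^2$ by
$$
\Psi(R)(\delta s)=(b\eps\delta)^{-1}\,\Pi(\Phi\circ X)(s)+\big(|D|(R-\tilde R)\big)(\delta s).
$$
The two terms have disjoint spectra. So $\Psi(R)=0$ implies that $R=\tilde R$ and $\Pi(\Phi\circ X)=0$.

By \eqref{fold},
$$
S(\rho)-S(\lambda_0)=-b\eps\delta\big(f(\tilde R)+O(\eps|\tilde R|)\big).
$$
Removing the frequencies above $\nu/\delta$ from a function bounded in $H^1$ changes it by $O(\delta/\nu)$ in $L^2$. Hence \eqref{red} gives
$$
\Psi(R)=|D|R-f(R)+E(R),\qquad\|E(R)\|\le C\nu+o(1).
$$
The map $\mathcal T(R)=R-A^{-1}\Psi(R)$ therefore satisfies
$$
\|\mathcal T(R)-R_0\|_{H^1}\le C\big(\|R-R_0\|_{H^1}^2+\nu\big)+o(1).
$$
For small $\nu$, and then small $\eps$, it maps the ball of even functions $\|R-R_0\|_{H^1}\le2C\nu$ into itself.

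We check that $\mathcal T$ is weakly continuous. Let $R_j\rightharpoonup R$ in $H^1$. Then $r_j\to r$ and $X_j\to X$ locally uniformly with all derivatives. The kernels $k$ of Lemma \ref{LT} converge pointwise, with the majorant $C(1+h^2)^{-1}$. So every weak limit of $(v_j,\sigma_j)$ solves \eqref{aux} for $r$, and by uniqueness $(v_j,\sigma_j)\rightharpoonup(v,\sigma)$. By \eqref{dPhi}, the derivatives of $\Phi_j\circ X_j$ converge locally uniformly to that of $\Phi\circ X$. These functions are bounded in $L^2$, so they converge weakly to $\Phi\circ X$.

The Schauder--Tychonoff theorem now gives a fixed point. By Proposition \ref{Pflux} the corresponding $\eta$ solves \eqref{Bab}. Letting $\nu\to0$ sufficiently slowly as $\eps\to0$, we obtain $\|R-R_0\|_{H^1}\to0$.

\smallskip
\emph{Step 2. The solution is a non-periodic wave.}
The function $\eta$ has finite $C^{1,1/2}$ norm. By Lemma \ref{LT}, $z'\circ X=1+(Tu+iu')/\rho$ is uniformly within $O(\eps)$ of $W/\lambda_*$, where $W$ belongs to $U_*$. Hence $\inf\Re z'>0$, and we have a steady wave with an even profile $Y$.

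By \eqref{eta1} and $\dot m\ne0$, the function $\eta_1=\chi_1*\eta-m(\lambda_0)$ belongs to $L^2$ and has norm at least $C^{-1}N/\delta-CN>0$. If $Y$ were periodic, then $\eta$ and $\eta_1$ would be periodic, which is impossible.

\smallskip
\emph{Step 3. Behaviour at infinity.}
Now $\eps$ and $\nu$ are fixed. Put $U_0=U(\cdot;\lambda_0)$ and $\tilde v=u-U_0\in H^2$, and let $L^0$ be the Fr\'echet derivative at $U_0$. We first show that $\int_0^sr$ has a limit as $s\to\infty$. The point is that terms quadratic in $r$ and $\tilde v$ are integrable.

By \eqref{Gam} and the Cauchy--Schwarz inequality, $k_2\in L^1(\R^2)$ and $K$ maps $L^2$ into $L^1$. Since $k_1$ annihilates periodic functions, $Ku$ and $Ku^2$ belong to $L^1$. Also $|D|\tilde v^2\in L^1$, because $\tilde v^2\in W^{2,1}$. Expanding \eqref{aux} with $\sigma=0$, we get
\begin{equation}\label{l1}
L^0\tilde v-rU_0=g,\qquad g\in L^1\cap L^2 .
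\end{equation}

Let $\mathcal W$ be the algebra of functions which agree near $\mu=0$ with the Fourier transform of an integrable function. It contains all functions that are of class $H^1$ near $0$. We claim that the Fourier transforms of $U_*'\tilde v$ and $U_0\tilde v$ belong to $\mathcal W$.

For the first, note that $\tilde v-v-r\,\partial_\lambda U(\cdot;\lambda_0)\in L^1$. The claim follows from $\Pi(U_*'v)=0$ and $\av{U_*'\,\partial_\lambda U}=0$.

For the second, $\Phi'=0$ gives $\Phi=0$. Since $q\in L^1$, \eqref{Phi} shows that $A_\chi u^2-2S(\lambda_0)\in L^1$. Expand the kernel in \eqref{Achi} in powers of $r$. The term of order zero is $\chi_0(h)=\lambda_0\chi(\lambda_0h)$. The linear term is
$$
\partial_h\big[\chi(\lambda_0h)\,h\,(\Gamma(s,s+h)-\lambda_0)\big].
$$
It maps $L^2$ into $L^1$. As a function of $h$ it has integral zero and spectrum in $(-1,1)$, so it annihilates periodic functions. The remainder is in $L^1(\R^2)$. Hence $A_\chi u^2-\chi_0*u^2\in L^1$, and so $\chi_0*(U_0\tilde v)\in L^1$. This proves the claim.

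For small $\mu$ solve
$$
L^0_\mu\phi_\mu+\sigma_\mu U_*'=U_0,\qquad\av{U_*'\phi_\mu}=0 .
$$
This is a small perturbation of \eqref{bord}. The solution is Lipschitz in $\mu$ with values in $H^2\times\mathbb C$, and $\phi_0=\partial_\lambda U(\cdot;\lambda_0)$. Pairing the Bloch component of \eqref{l1} with $\phi_\mu$ gives
$$
\av{U_0,\phi_\mu}\,\hat r(\mu)=\widehat{U_0\tilde v}(\mu)-\bar\sigma_\mu\widehat{U_*'\tilde v}(\mu)-\sum_j\hat g(\mu+j)\,\overline{\phi_{\mu,j}},
$$
where $\phi_{\mu,j}$ are the Fourier coefficients of $\phi_\mu$. Their $H^1$ norms in $\mu$ are summable over $j$, so the right-hand side belongs to $\mathcal W$. Since $\av{U_0,\phi_0}=\dot S(\lambda_0)\ne0$, we conclude that $\hat r\in\mathcal W$.

Thus $r$ is the sum of an integrable function and of a function in $L^2$ whose spectrum avoids a neighbourhood of $0$. The latter has a primitive in $H^1$. Therefore $\int_0^sr$ converges as $s\to\pm\infty$.

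Finally, the abscissa of the surface point with parameter $s$ satisfies $dx/ds=\rho+Tu$. Hence
$$
x(s)=\lambda_0s+\Hh U_0+\Hh\tilde v+\int_0^s(r-Ku).
$$
The first two terms give the abscissa for the Stokes wave $U_0$. The third tends to zero, and the last is odd and tends to limits $\pm x_0$. The functions $\tilde v$, $\tilde v'$, $|D|\tilde v$, $r$ and $Ku$ belong to $H^1$, so they tend to zero as well. This proves \eqref{asym} and the theorem. \qed

\end{document}
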